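\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{context}[thm]{Context}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}\newcommand{\bG}{\mathbb G}\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
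\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}\newcommand{\fL}{\mathfrak L}\newcommand{\fD}{\mathfrak D}
\newcommand{\Mbar}{\overline{\mathcal M}}\newcommand{\Dbar}{\overline{\Delta}}
\newcommand{\tw}{\mathrm{tw}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pur}{Pur}\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\GBun}{GBun}\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\gl}{gl}

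\begin{document}
\title{Gromov--Witten theory of stacks with good moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $K$-theoretic Gromov--Witten classes in all genera for any smooth quotient stack with a projective good moduli space, at any sufficiently positive level, and we prove the splitting axiom for them. Stabilizers may have positive dimension. The moduli problem classifies maps from curves with diagonalizable stabilizers at the nodes. It is unbounded, and finiteness comes from a $\Theta$-stratification.

In the splitting axiom, the diagonal of the target is replaced by a modular compactification. We deduce the WDVV equations and an associative quantum product. For $B\mathrm{GL}_N$ we obtain an explicit gluing law for the invariants of Halpern-Leistner and Fernandez Herrero.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

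\section{Introduction}

The Gromov--Witten theory of a projective manifold rests on two facts. Maps from curves have a compact moduli space, so they can be counted. A map from a nodal curve is a map from its normalization subject to a diagonal condition, so the counts obey the splitting axiom \cite{KM}. The second fact turns a list of numbers into an algebraic structure: it yields the WDVV equations and the quantum product. This picture extends to Deligne--Mumford stacks \cite{AV,AGV} and to $K$-theory \cite{Giv,Lee}.

Both facts fail when the target has stabilizers of positive dimension. The maps form an unbounded stack, and the diagonal is not proper. Frenkel, Teleman and Tolland \cite{FTT} proposed that a theory should exist nonetheless, in $K$-theory and after twisting by a level, and they constructed invariants for $B\bG_m$. Halpern-Leistner and Fernandez Herrero \cite{HF} did so for $B\GL_N$. They found that the resulting operations on $\Rep(\GL_N)$ violate WDVV, and they left open which algebraic structure lies behind their invariants.

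We construct the theory, including its splitting axiom, for the following targets.

\begin{context}\label{context}
Let $\cX=U/\GL_N$ be a smooth stack of finite type over $\bC$, with affine diagonal and with a projective good moduli space $\cX\to X$. We write $\cE$ for the rank $N$ bundle defined by the presentation.
\end{context}

Examples are $BG$ for any reductive group $G$, the GIT stack $Z^{ss}/G$ of a projective $G$-manifold with strictly semistable points allowed, and the stack of semistable bundles of given rank and degree on a smooth curve.

\begin{defn}[Admissible level]\label{d:admissible}
A \emph{level} is a formal difference $\cR=\cR_+-\cR_-$ of vector bundles on $\cX$. It is \emph{admissible} if there is an $\epsilon>0$ such that, for every $x\in\cX(\bC)$ and every $\bG_m\to\Aut(x)$,
\[
\sum_w w^2\dim \cR_w-\sum_{w<0}w^2\dim (T_\cX)_w\ \geq\ \epsilon\sum_w w^2\dim\cE_w .
\]
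Here $\dim(-)_w$ is the virtual dimension of the weight $w$ part of the fiber at $x$.
\end{defn}

The level $k\cE$ is admissible for $k\gg0$. For a Deligne--Mumford stack every level is admissible. For $BG$ the condition is that of Teleman and Woodward \cite{TW}.

In Section \ref{s:maps} we define a derived stack $\cM_{g,n}(\cX,\beta)$ of stable maps. Only the class $\beta\in H_2(X)$ is fixed, and all degrees in $\cX$ above it are included. The definition involves an auxiliary triangulation and an integer $r$. There are morphisms
\[
c:\cM_{g,n}(\cX,\beta)\to\Mbar_{g,n},\qquad \ev:\cM_{g,n}(\cX,\beta)\to I^n,\qquad I:=\Map(B\mu_r,\cX),
\]
where $\Mbar_{g,n}$ is read as a point if $2g-2+n\le0$. The stack $I$ is smooth and contains $\cX$ as an open and closed substack. Let $\pi$ and $f$ be the universal curve and map. The cotangent line at the $j$th marking comes with an $r$th root $\bL_j$. For a smooth stack $B$ of finite type and $P\in\Perf(I^n\times B)$, put
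\[
\cL:=\det(R\pi_*f^*\cR)^{-1},\qquad
\cF(P):=\cL\otimes\ev^*P\otimes\bigotimes_{j=1}^n\bigl(\cO\oplus\bL_j\oplus\dots\oplus\bL_j^{r-1}\bigr).
\]

\begin{introthm}[Finiteness]\label{t:A}
If $\cR$ is admissible, then $\Omega_{g,n,\beta}(P):=Rc_*\cF(P)$ is a perfect complex on $\Mbar_{g,n}\times B$. If $P$ is supported on $\cX^n\times B$, this complex is independent of the triangulation, of $r$, and of the presentation of $\cX$.
\end{introthm}

The \emph{Gromov--Witten classes} of $(\cX,\cR)$ are the homomorphisms
\[
\Omega_{g,n}:=\sum_\beta Q^\beta\,\Omega_{g,n,\beta}\ :\ K(I^n\times B)[[Q]]\to K(\Mbar_{g,n}\times B)[[Q]].
\]
Our main result describes their restriction to the boundary.

\begin{introthm}[Splitting axiom]\label{t:B}
Let $\cR$ be admissible. There is a class $\eta\in K(I\times I)[[Q]]$, given by \eqref{e:eta} and independent of $g$ and $n$, such that
\begin{align*}
\gl^*\Omega_{g,n}(P)&=\Omega_{g-1,n+2}(P\boxtimes\eta),\\
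\gl^*\Omega_{g,n}(P)&=(\Omega_{g_1,n_1+1}\boxtimes\Omega_{g_2,n_2+1})(P\boxtimes\eta)
\end{align*}
for the gluing morphisms from $\Mbar_{g-1,n+2}$ and from $\Mbar_{g_1,n_1+1}\times\Mbar_{g_2,n_2+1}$ to $\Mbar_{g,n}$. The two factors of $\eta$ are inserted at the glued markings, in either order.
\end{introthm}

One turns a marking into an output by inserting the first factor of $\eta$ there. Theorem \ref{t:B} then says that gluing an output to an input corresponds to composing operations.

\begin{coroll}[WDVV]\label{c:wdvv}
The product $P_1*P_2:=\Omega_{0,3}(P_1\boxtimes P_2\boxtimes\eta)$ on $K(I)[[Q]]$ is commutative and associative.
\end{coroll}

If $\cX$ is a variety we may take $N=0$ and $r=1$. We recover quantum $K$-theory \cite{Lee}, with the level structure of \cite{RZ}. If $\cX=B\GL_N$ and $\cR=k(\cE\oplus\cE^\vee)$, we recover the level $k$ invariants of \cite{HF} with input markings only, summed over degrees. In that case Theorem \ref{t:example} gives
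\[
\eta=\sum_{k>\lambda_1\ge\dots\ge\lambda_N\ge-k}V_\lambda\boxtimes V_\lambda^\vee .
\]
So these invariants do satisfy WDVV, and the gluing law in every genus, once outputs are formed with this kernel instead of the positive markings of \cite{HF}.

We do not prove an axiom for forgetting a marking, and we do not assert that $*$ has a unit. Context \ref{context} also excludes quotients $Z/G$ without a good moduli space.

\subsection*{Structural results}
We call a morphism \emph{projective} if it is proper, relatively Deligne--Mumford, and has a relatively ample line bundle over every quasi-compact open substack of the target. The theorems above are deduced from the following one.

\begin{introthm}\label{t:C}
In Context \ref{context}, the following hold.
\begin{enumerate}
\item $\cM_{g,n}(\cX,\beta)$ is a quasi-smooth algebraic stack with affine diagonal. It satisfies the existence part of the valuative criterion for properness.
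\item It has a well-ordered $\Theta$-stratification. The open stratum and the centers of the other strata are projective over stacks with proper good moduli spaces.
\item The morphism $(\mathrm{id},\mathrm{inv}):I\to I\times I$ factors as an open immersion into a smooth stack $\Dbar$, with normal crossings complement, followed by a proper morphism.
\end{enumerate}
\end{introthm}

\subsection*{Concrete description of the moduli problem}
Informally, a degenerating map to $\cX$ has a monodromy around each vanishing cycle, whose logarithm is a point of $\bR^N$ modulo the affine Weyl group. For a Deligne--Mumford target there are finitely many possibilities, and each is realized by an orbifold node. In general the monodromy varies continuously. We triangulate $\bR^N$ and allow one kind of node for each simplex. A vertex gives an orbifold node, and an $m$-simplex gives a node with stabilizer $\mu_r\times\bG_m^m$.

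If the simplices are small, every vector bundle that enters the problem has a torsion-free pushforward to the coarse curve, given by the explicit formula \eqref{e:sections}. Properness, independence of choices and gluing are all derived from that formula.

\subsection*{Comparison with previous work in the literature}
Extending stable maps and Gromov--Witten invariants to Artin stacks is a long-standing problem; see the introduction of \cite{HFIS}. For quotient stacks with a projective good moduli space, Di Lorenzo and Inchiostro \cite{DLI1} defined a functor of twisted maps and proved the existence part of the valuative criterion. When there is a properly stable point, they obtained a compactification by enlarging the target and using quasimaps \cite{DLI2}. Degenerations of the stack of maps to $BG$ were built by Solis \cite{Sol} and Balaji \cite{Bal}. As far as we know, invariants of the kind in Theorem \ref{t:A} with infinite stabilizers had been constructed only for $B\bG_m$ and $B\GL_N$. The closest antecedent of Theorem \ref{t:B} is Kausz's factorization of theta functions on the stack of Gieseker bundles over a curve with one node \cite{Kau2}, which uses his compactification of $\GL_N$ \cite{Kau1}.

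Several of our tools are borrowed. We use the theorem of \cite{HF} that Gieseker bundles are projective over pure sheaves, and their strategy of pulling back a stratification from a stack of sheaves. Monotonicity is proved by the method of \cite{HFJ}, and the comparison of quadratic and linear weights goes back to \cite{TW}. Our twisted curves generalize the logarithmic description of orbifold curves in \cite{Ols2}. For $BG$, the stack $\Dbar$ is a variant of the group compactifications of Martens and Thaddeus \cite{MT}, and the hyperbolas in its definition appear in \cite{Dri}. The correction by two-point invariants in \eqref{e:eta} is that of Givental and Lee.

\subsection*{Notation}
All stacks are over $\bC$, and $K(-)$ is the Grothendieck group of perfect complexes. Fiber products are derived. Properness and similar properties refer to classical truncations. We write $\Theta=\mathbb A^1/\bG_m$. A \emph{divisor} is a line bundle with a section, that is, a map to $\Theta$, and divisors are written multiplicatively. We write $\fM=\fM_{g,n}$ for the stack of prestable curves. The stack $\Pur\to\fM$ classifies flat families of pure one-dimensional sheaves of rank $N$ on every component. The bundle associated with a rank $N$ bundle $E$ and a representation $V$ is $E(V)$.

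\medskip\noindent\textbf{Intrinsic GIT.} We use the language of \cite{HL1} and the following three results, for stacks locally of finite type with affine diagonal.
\begin{enumerate}
\item[(G1)] \cite[Thm.~B]{HL1}. Let $\nu$ be the numerical invariant given by a rational line bundle and a rational quadratic norm. If $\nu$ is strictly $\Theta$-monotone and satisfies HN boundedness, it defines a $\Theta$-stratification. If it is also strictly $S$-monotone and the semistable locus is quasi-compact, that locus has a separated good moduli space.
\item[(G2)] \cite[Thm.~6.5]{AHH}. If a stack $\cY$ with a well-ordered $\Theta$-stratification satisfies the existence part of the valuative criterion, so does each open union of strata $\cY_{\le b}$.
\item[(G3)] \cite[\S\S2--3]{HL2}; compare \cite[Prop.~4.5]{HF}. Let $\cY$ be quasi-smooth and of finite type, with a morphism to a smooth affine scheme $B$. Let $\cS$ be a closed $\Theta$-stratum, and suppose that coherent sheaves on its center $\cZ$ have finite cohomology over $B$. Then $R\Gamma_\cS(\cY,F)$ is perfect over $B$ for every $F\in\Perf(\cY)$. It vanishes if all weights of $F|_\cZ\otimes\det(T_\cY|_\cZ^{<0})$ are negative.
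\end{enumerate}
Our sign convention is that the tangent directions to a stratum have weights $\ge0$.

\section{The stack of stable maps}\label{s:maps}

In this section we define the moduli problem and show that it is projective over a stack of decorated sheaves on ordinary nodal curves.

\subsection{Triangulations}
The group $W=\bZ^N\rtimes S_N$ acts on $\bR^N$. Consider the hyperplanes on which a coordinate, or a difference of two coordinates, is an integer. They cut out the \emph{standard triangulation} $\cT_0$. Its simplices have vertices $v_0<\dots<v_m\le v_0+(1,\dots,1)$ in $\bZ^N$, for the coordinatewise order.

\begin{defn}[Triangulation]
A \emph{triangulation} is a pair $(\cT,r)$, where $\cT$ is a simplicial subdivision of $\cT_0$ with vertices in $\frac1r\bZ^N$, invariant under $W$ and $-1$. We require that there be an invariant rational piecewise linear function which is convex on each simplex of $\cT_0$ and has the simplices of $\cT$ as its domains of linearity there.

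It is \emph{adapted} to a representation $V$ of $\GL_N$ if every weight of $V$ maps every simplex into an interval $[k,k+1]$ with $k\in\bZ$.
\end{defn}

Every triangulation is adapted to the standard representation, its dual, and the adjoint representation.

\begin{lemma}\label{l:triang}
\begin{enumerate}[(a)]
\item Given finitely many representations and rational polyhedra, there is a triangulation adapted to the representations in which each polyhedron is a union of simplices.
\item An element of $W$ that preserves a simplex of $\cT$ fixes it pointwise.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Choose a finite set of integral linear forms $\alpha$, stable under $S_N$ and $-1$, which contains the coordinates, their differences and the given weights. Enlarge it until each polyhedron is cut out by inequalities $\alpha\ge k$ with $k\in\bZ$. The hyperplanes $\alpha=k$ cut $\bR^N$ into polytopes, and we take the barycentric subdivision.

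Let $q$ be the piecewise linear interpolation of $k\mapsto k^2$. Subtract from $\sum_\alpha q\circ\alpha$ the function that agrees with it on $\bZ^N$ and is affine on standard simplices. The difference is invariant, and on each standard simplex it is convex with the polytopes as domains of linearity. Lowering it slightly at the barycenters, in order of decreasing dimension, gives the required function.

(b) The element preserves the smallest standard simplex containing the given one. It shifts the sum of the coordinates by a constant, which must then be zero. This sum separates the vertices of a standard simplex.
\end{proof}

\subsection{Twisted curves}
A prestable curve $C\to S$ with markings $p_j$ induces a locally free log structure $M_C$ on $S$. At a geometric point its generators are the smoothing parameters $t_e$ of the nodes $e$, viewed as divisors.

\begin{defn}[Twisting]
A \emph{twisting} of order $r$ consists of:
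\begin{enumerate}
\item a morphism $M_C\to M$ of locally free log structures such that, at every geometric point, the generators $t_i$ of $M$ are partitioned into nonempty sets $J_e$ and the morphism is given by $t_e\cong\prod_{i\in J_e}t_i^r$;
\item an $r$th root $\bL_j$ of the cotangent line at each marking.
\end{enumerate}
\end{defn}

Condition (1) is open in Olsson's stack of log structures over $\fM$ \cite{Ols1}. Hence curves with a twisting form a smooth algebraic stack $\fM^\tw$. It is flat over $\fM$, and the $t_i$ are the local branches of a normal crossings divisor on it.

Near a node, the log structure of $C$ provides two divisors $x,y$ and an isomorphism $xy\cong t_e$.

\begin{defn}[Twisted curve]
The \emph{twisted curve} $\rho:\cC\to C$ of a twisting is defined as follows. Near a node $e$, it classifies divisors $x_i,y_i$ for $i\in J_e$, with isomorphisms
\[
x_iy_i\cong t_i,\qquad \textstyle\prod x_i^r\cong x,\qquad\prod y_i^r\cong y
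\]
compatible with $xy\cong\prod t_i^r$. Near a marking it is the $r$th root stack, and $\bL_j$ identifies the gerbe there with $B\mu_r\times S$. Elsewhere $\rho$ is an isomorphism.
\end{defn}

The stack described near a node is isomorphic to $C$ where $x$ or $y$ is invertible. It is unchanged by permuting $J_e$, exchanging $x$ and $y$, or omitting an index for which $t_i$ is invertible. So the local descriptions glue. \'Etale locally on $C$, the morphism $\rho$ is the pullback of
\begin{equation}\label{e:chart}
\Spec\bigl(\cO_S[x_i,y_i]/(x_iy_i-t_i)\bigr)\big/H\ \longrightarrow\ \Spec\cO_S[x,y]/(xy-t_e).
\end{equation}
Here $H=\{h\in\bG_m^{J_e}:\prod h_i^r=1\}$ acts by $(h_ix_i,h_i^{-1}y_i)$.

The ring on the left has an $\cO_S$-basis of monomials $z^b$, $b\in\bZ^{J_e}$, whose $i$th factor is $x_i^{b_i}$ if $b_i\ge0$ and $y_i^{-b_i}$ otherwise. The invariant monomials are the powers of $x$ and of $y$. Thus $\cC$ is flat over $S$ and $\rho$ is a good moduli space. In particular $\rho_*$ is exact, commutes with base change on $S$, and takes vector bundles to $S$-flat coherent sheaves \cite{Alp}.

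\subsection{Vector bundles near a node}
For $a\in(\frac1r\bZ)^{J_e}$, let $\cO(a)$ be the line bundle on \eqref{e:chart} whose sections are spanned by the monomials $z^{r(k-a)}$, $k\in\bZ$. It depends only on $a$ modulo constant integer vectors. For a tuple $v=(v_i)_{i\in J_e}$ in $\frac1r\bZ^N$, let $E_v$ be the sum of the $N$ line bundles given by the coordinates of $v$. Then $E_v(V)=\bigoplus_\alpha\cO(\alpha(v))$, summed over the weights $\alpha$ of $V$.

The fiber of $\rho$ over a node has a unique closed point $BH$. A bundle $E$ of rank $N$ agrees there with some $E_v$. Since $\rho_*$ is exact, this isomorphism extends over an \'etale neighborhood of the node in $C$. We call $v$ the \emph{type} of $E$. It is well defined up to $W$, and it changes sign when the branches are exchanged. The types at nearby nodes are subtuples of $v$.

\begin{defn}[Stable and moderate bundles]
A rank $N$ bundle on $\cC$ is \emph{$\cT$-stable} if, at each node, the entries of its type are distinct and are the vertices of a simplex of $\cT$. A bundle of any rank is \emph{moderate} if, near each node, it is a sum of line bundles $\cO(a)$ with all $a_i\in[0,1]$.
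\end{defn}

Both conditions are open, and subbundles of moderate bundles are moderate. If $E$ is $\cT$-stable and $\cT$ is adapted to $V$, then $E(V)$ is moderate.

\begin{lemma}\label{l:moderate}
If all $a_i\in[0,1]$, then
\begin{equation}\label{e:sections}
\rho_*\cO(a)=\cO_S[x]\,u_+\oplus\cO_S[y]\,u_-,\qquad u_+=\prod x_i^{r(1-a_i)},\quad u_-=\prod y_i^{ra_i}.
\end{equation}
The pushforward of a moderate bundle is a flat family of pure sheaves.
\end{lemma}
\begin{proof}
The monomial $z^{r(k-a)}$ is $x^{k-1}u_+$ for $k\ge1$ and $y^{-k}u_-$ for $k\le0$. The relations are $xu_-=\prod t_i^{ra_i}u_+$ and $yu_+=\prod t_i^{r(1-a_i)}u_-$. On a fiber where all $t_i$ vanish we therefore get $\cO_C$ if $a=0$ or $a=1$, and the structure sheaf of the normalization otherwise.
\end{proof}

We record two elementary facts that will be used repeatedly.

\begin{lemma}\label{l:hartogs}
Let $G$ be a flat family of pure sheaves on a nodal curve over a normal noetherian base. Local sections of $G$ extend uniquely across any closed set that misses the generic fibers and is finite in the fibers over points of codimension one.
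\end{lemma}
\begin{proof}
Depth is the sum of the depths on the base and on the fiber. So $G$ has depth at least two along such a set.
\end{proof}

\begin{lemma}\label{l:descent}
Let $S$ be strictly henselian, and fix a type $v$ at each node of the closed fiber. Let $\gamma:\cC'\to\cC$ be an isomorphism away from the nodes of $C$, and suppose that $\rho_*\End(E_v)=(\rho\gamma)_*\End(\gamma^*E_v)$. Then $\gamma^*$ identifies the groupoid of bundles of these types with the groupoid of bundles on $\cC'$ that are isomorphic to $\gamma^*E_v$ over an \'etale neighborhood of each node.
\end{lemma}
\begin{proof}
The assertion is \'etale local on $C$. Near a node, both kinds of bundles are torsors under the same sheaf of groups.
\end{proof}

\subsection{Stable maps}
The morphism $U\to X$ is representable and cohomologically affine, hence affine. Below, the letter $V$ denotes representations of $\GL_N$ and the letter $A$ denotes line bundles on $X$. Since $X$ is projective, we can present $U$ as the zero scheme of an equivariant polynomial map $V\otimes A\to V'\otimes A'$ of vector bundles over $X$. We take $V$ to be a sum of mixed tensor powers of the standard representation. Likewise, every vector bundle on $\cX$ is a subbundle of some $\cE(V_1)\otimes A_1$ and a quotient of some $\cE(V_2)\otimes A_2$.

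A triangulation is \emph{fine} if it is adapted to $V$, to $V'$, and to such a pair $V_1,V_2$ for each of $\cR_+$, $\cR_-$ and $T_U$. We fix a fine triangulation $(\cT,r)$. We write $\cK=\Mbar_{g,n}(X,\beta)$ for the classical stack of Kontsevich stable maps.

\begin{defn}[Stack of stable maps]
A map $f:\cC\to\cX$ from a twisted curve is \emph{stable} if $f^*\cE$ is $\cT$-stable and the induced map $\bar f:C\to X$ is Kontsevich stable. We let $\cM=\cM_{g,n}(\cX,\beta)$ be the open substack of the derived mapping stack $\Map_{\fM^\tw}(\cC,\cX)$ where $f$ is stable and $\bar f$ has class $\beta$.
\end{defn}

The mapping stack is algebraic because $\cC$ is flat with a proper good moduli space \cite[Thm.~5.1.1]{HP}. Its tangent complex relative to $\fM^\tw$ is
\begin{equation}\label{e:tangent}
R\pi_*f^*T_\cX,\qquad T_\cX=[\End(\cE)\to T_U].
\end{equation}
This has amplitude $[-1,1]$, so $\cM$ is quasi-smooth. Restriction to the markings defines $\ev$. Over a classical base, $f$ is the same as a triple $(E,\bar f,s)$, where $E=f^*\cE$ and $s$ is a section of $E(V)\otimes A$ whose image in $E(V')\otimes A'$ vanishes.

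\begin{notn}
Let $\cB$ be the stack of twisted curves with a $\cT$-stable bundle. It is smooth over $\fM^\tw$. We write $\cB^\flat$ and $\cM^\flat$ for the variants in which no roots are taken at the markings.
\end{notn}

\subsection{Changing the triangulation}
Let $\cE''$ be a vector bundle of rank $N''\ge0$ on $\cX$. Then $\cE'=\cE\oplus\cE''$ gives another presentation. If $f$ is stable and $f^*\cE$ has type $\sigma$ at a node, the type of $f^*\cE'$ spans a simplex $\tilde\sigma\subset\bR^{N+N''}$ that projects isomorphically to $\sigma$. Up to the affine Weyl group only finitely many $\tilde\sigma$ occur, because $\cE''$ is a subbundle of some $\cE(V_1)\otimes A_1$.

A triangulation $(\cT',r')$ of $\bR^{N+N''}$ \emph{refines} $(\cT,r)$ if two conditions hold. First, every $\tilde\sigma$ and every $\sigma\times\bR^{N''}$ is a union of simplices. Second, the projection of every vertex has barycentric coordinates in $\frac r{r'}\bZ$ with respect to $\cT$. Refinements exist by Lemma \ref{l:triang}, with $r'$ sufficiently divisible. Let $\cM'^\flat$ be defined using $(\cE',\cT',r')$.

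\begin{prop}\label{p:refine}
There is a morphism $p:\cM'^\flat\to\cM^\flat$ that is locally the base change of a proper birational morphism of smooth toric Deligne--Mumford stacks. It satisfies $Rp_*\cO=\cO$ and $p^*\cL=\cL$, and it commutes with $c$ and $\ev$. When $N''=0$ there is a morphism $\cB'^\flat\to\cB^\flat$ with the same local form.
\end{prop}
\begin{proof}
Consider a morphism $M\to M'$ from a twisting of order $r$ to one of order $r'$. At a node it is given by $t_i\cong\prod_j(t'_j)^{c_{ij}}$, with $r\sum_ic_{ij}=r'$. The same monomials in the $x'_j$ and in the $y'_j$ define $\gamma:\cC'\to\cC$. We have $\gamma^*\cO(a)=\cO(a')$, where $a'_j=\frac r{r'}\sum_ic_{ij}a_i$ is a convex combination of the $a_i$. Moreover $\gamma^*u_\pm=u'_\pm$. So \eqref{e:sections} gives
\begin{equation}\label{e:same}
\rho_*G=\rho'_*\gamma^*G\quad\text{for every moderate }G.
\end{equation}

Let $\widetilde\cM$ classify a point $f$ of $\cM^\flat$ and a morphism $M\to M'$ such that $f\gamma$ is stable for $\cT'$. This condition says that the columns of $\frac r{r'}(c_{ij})$ are the barycentric coordinates of the vertices of a simplex of $\cT'$ inside $\tilde\sigma$. Subdivide the orthant $\bR_{\ge0}^{J_e}$ as the cone over $\cT'|_{\tilde\sigma}$, with the columns $(c_{ij})_i$ as generators of the rays. Then $\widetilde\cM\to\cM^\flat$ is locally the base change of the resulting toric morphism to $\prod_e\Theta^{J_e}$. Such a morphism has $Rp_*\cO=\cO$, and this persists under derived base change.

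We claim that $f\mapsto f\gamma$ is an equivalence $\widetilde\cM\to\cM'^\flat$. Let $f'$ be a point of the target over a strictly henselian base. At each node, the type of $f'^*\cE$ lies in a smallest simplex $\sigma$ of $\cT$. By Lemma \ref{l:triang}(b) this determines $(c_{ij})$, hence $M$ and $\gamma$. By \eqref{e:same} and Lemma \ref{l:descent}, $f'^*\cE$ descends uniquely to a bundle $E$ of type $\sigma$. Applying \eqref{e:same} to $E(V)$ and $E(V')$, the section $s$ descends uniquely and satisfies the equations of $U$. This proves the claim on classical truncations.

The stack of morphisms $M\to M'$ is \'etale over the stack of twistings $M'$, since both are \'etale over the stack of log structures over $\fM$. So \eqref{e:tangent} and \eqref{e:same} show that the tangent complexes agree, and the claim follows. Equation \eqref{e:same} also gives $p^*\cL=\cL$. The argument for $\cB^\flat$ is the same, without $\bar f$ and $s$.
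\end{proof}

\subsection{Properness over the stack of decorated sheaves}
Write $V=\bigoplus_k\mathrm{std}^{\otimes m_k}\otimes(\mathrm{std}^\vee)^{\otimes m'_k}$.

\begin{defn}[Stack of decorated sheaves]
The stack $\Dec$ classifies a point $\bar f:C\to X$ of $\cK$, a sheaf $F\in\Pur$ on $C$, and a homomorphism
\[
s:\ \bigoplus_k F^\vee(-\textstyle\sum p_j)^{\otimes m_k}\otimes F^{\otimes m'_k}\longrightarrow \bar f^*A .
\]
\end{defn}

The formation of $F^\vee$ commutes with base change because $C$ is Gorenstein. So $\Dec$ is affine and of finite type over $\Pur\times_\fM\cK$, and it has affine diagonal. Away from the nodes and markings, $s$ is a section of $F(V)\otimes A$. The main result of this section is the following.

\begin{thm}\label{t:proj}
Pushforward along $\rho$ defines a projective morphism $\Phi:\cM\to\Dec$.
\end{thm}

We first identify the simplest case with the stack of pure Gieseker bundles of \cite{HF}.

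\begin{lemma}\label{l:gieseker}
For the triangulation $(\cT_0,1)$ there is an isomorphism $\cB\cong\GBun_{g,n,0}(N)$ over $\Pur$. It preserves $R\pi_*E$ and $R\pi_*E^\vee$.
\end{lemma}
\begin{proof}
Take a twisting of order $1$ with a total order on each $J_e=\{0,\dots,m\}$, reversed when the branches are exchanged. Remove from $\cC$ the loci $x_i=y_j=0$ for $i<j$. What remains is a prestable curve $C'$, covered by the charts $x_iy_i=t_i$, in which the node is replaced by a chain of $m$ projective lines. The $t_i$ are the smoothing parameters of its nodes. This is the standard identification of ordered factorizations of the $t_e$ with contractions $C'\to C$ of rational bridges; see \cite{ACFW}.

The bundle $\cO(a)$ has degree $a_i-a_{i-1}$ on the $i$th line. By \cite[Lem.~3.12]{HF} and its proof, a bundle on $C'$ is a pure Gieseker bundle exactly when it agrees on each chain with $E_v$, for a standard simplex $v$ listed in increasing order. Each summand of $E_v$, $E_v^\vee$ and $\End(E_v)$ has degree zero on all lines, except for at most one $+1$ and at most one $-1$. So these bundles have no $H^1$ on the chain.

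This has two consequences. An isomorphism with $E_v$ on the chain lifts to an \'etale neighborhood of the node of $C$. Also, the pushforwards of the three bundles from $C'$ commute with base change. They therefore agree with the pushforwards from $\cC$, since over the universal base $\cC$ is smooth and $\cC\smallsetminus C'$ has codimension two. Now apply Lemma \ref{l:descent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:proj}]
Lemma \ref{l:moderate} gives a morphism $\cB\to\Pur$, which factors as
\[
\cB\to\cB^\flat\to\GBun_{g,n,0}(N)\to\Pur .
\]
Bundles on a root stack are parabolic bundles \cite{Bor}, so the first arrow is a $\mu_r^n$-gerbe over a finite union of flag bundles. Standard simplices are unimodular, so $(\cT,r)$ refines $(\cT_0,1)$. The second arrow is then given by Proposition \ref{p:refine} and Lemma \ref{l:gieseker}. It is projective, because the convex function of $\cT$ defines a relatively ample boundary divisor. The third arrow is projective once the curve is polarized, by \cite[Thm.~3.24]{HF}. Hence $\cB\times_{\Pur}\Dec\to\Dec$ is projective.

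Let $F=\rho_*E$. Away from the nodes we have $F^\vee(-\sum p_j)\subset\rho_*(E^\vee)$. Over the smooth stack $\cB$ this map extends across the nodes by Lemma \ref{l:hartogs}. So a section of $E(V)\otimes A$ induces a decoration of $F$, which defines $\Phi$.

Over $\cB\times_\fM\cK$, both the sections of $E(V)\otimes A$ and the decorations are represented by spectra of symmetric algebras of coherent sheaves. The map between them is linear. It is injective on field-valued points because $\rho_*E(V)$ is pure, so it is a closed immersion. The equations of $U$ are a further closed condition. Thus $\cM$ is closed in $\cB\times_{\Pur}\Dec$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}(1)]
The diagonal is affine by Theorem \ref{t:proj}, so only the valuative criterion remains. Let $R$ be a discrete valuation ring with uniformizer $\varpi$, and let $f$ be a stable map over its fraction field. We extend $R$ freely. As $\cK$ is proper, $\bar f$ extends to $C\to X$ over $R$.

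At a generic point $\xi$ of the special fiber, $\cO_{C,\xi}$ is a discrete valuation ring with uniformizer $\varpi$. By \cite[Thm.~1.1]{BIS}, a generic lift along a good moduli space morphism extends over a root stack of such a ring. After adjoining a root of $\varpi$, we thus obtain at each $\xi$ a lattice in the generic fiber of $E$ for which $s$ is regular.

These lattices and the generic sheaf $\rho_*E$ define a sheaf on the complement of finitely many points of $C$. Its direct image on $C$ is an $R$-point of $\Pur$. Indeed, its pushforward along a finite map $C\to\bP^1_R$ is reflexive on a regular surface, hence locally free. This point lifts to $\cB$ by properness. The section $s$ extends by Lemmas \ref{l:moderate} and \ref{l:hartogs}, and it satisfies the equations of $U$ by flatness.
\end{proof}

\section{The \texorpdfstring{$\Theta$}{Theta}-stratification}

In this section we stratify $\Dec$ and lift the stratification to $\cM$. The implied constants in $O(-)$ depend on $g$, $n$, $\beta$ and our fixed choices, and not on the point or the stratum.

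\subsection{The numerical invariant}
Polarize the curves in $\cK$ by $\omega_C(\sum p_j)\otimes\bar f^*\cO_X(3)$, with $\cO_X(1)$ ample. Let $h_\xi$ be the degree of the component with generic point $\xi$, and put $\rk G=\sum_\xi h_\xi\dim G_\xi$.

By the Rees construction and Lemma \ref{l:hartogs}, a filtration $\phi$ of $(F,s)$ is a descending filtration of $F$ by saturated subsheaves such that $s$ lies in the part of weight $\ge0$ of $F(V)_\xi\otimes A$, for every $\xi$. We allow rational weights. Fix any $\theta\in\bQ$ and put
\[
\ell(\phi)=\sum_u u\,\bigl(\chi(\gr_uF)-\theta\rk\gr_uF\bigr),\qquad\|\phi\|^2=\sum_uu^2\rk\gr_uF .
\]

To treat the centers of the strata at the same time, let $\Dec^{\gr}$ be the stack of pairs $(F,s)$ with a grading $\lambda$, written $F=\bigoplus_{w\in\bQ}F_w$, for which $s$ has weight zero. It contains $\Dec$ as the open and closed substack $\lambda=0$. Its filtrations are the filtrations by graded subsheaves. We set
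\[
\langle\lambda,\phi\rangle=\sum_{w,u}wu\,\rk\gr_uF_w,\qquad \nu(\phi)=\frac{\ell(\phi)-\langle\lambda,\phi\rangle}{\|\phi\|}.
\]
The numerator is the weight of a rational combination of determinants of cohomology of the $F_w$ and their twists. So $\nu$ is a numerical invariant of the kind in (G1).

\subsection{Monotonicity}
Let $R$ be a complete discrete valuation ring. Let $Y$ be $\Spec R[t]$ or $\Spec R[t,t']/(tt'-\varpi)$, with its usual $\bG_m$-action and fixed closed point $o$. Strict $\Theta$- and $S$-monotonicity ask that an equivariant family over $Y^\circ=Y\smallsetminus o$ extend to a proper equivariant modification $\Sigma\to Y$, isomorphic to $Y$ over $Y^\circ$, with $\nu$ strictly increasing along the fixed points of $\Sigma_o$. These points are ordered so that the weights of an anti-ample line bundle increase \cite[Def.~2.22, Rem.~2.23]{HF}.

\begin{prop}\label{p:monotone}
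The invariant $\nu$ on $\Dec^{\gr}$ is strictly $\Theta$-monotone and strictly $S$-monotone.
\end{prop}
\begin{proof}
Let $(F,s)$ be a family over $Y^\circ$. Since $\cK$ is separated and Deligne--Mumford, the underlying stable map comes from $R$. Choose a finite flat map $q:C\to\bP^1_R$, and let $G$ be the reflexive extension of the vector bundle $q_*F$ to the regular threefold $\bP^1_Y$. It is locally free off finitely many points.

Homogeneous sections of $G^\vee(m)$, for $m\gg0$, give an equivariant map $G\to G'$ to a sum of line bundles which is an isomorphism on an invariant open set $O$ meeting $\bP^1_o$. The only invariant neighborhood of $o$ is $Y$, so $O$ meets every fiber. Thus $G'/G$ is finite and flat over $Y^\circ$. Let $\Sigma$ be the normalized closure of the resulting section of the Quot scheme of $G'$, with universal sequence
\[
0\to\widetilde G\to G'\to Z\to0 .
\]
The sheaf $Z$ is flat over $\Sigma$ and vanishes on $O$ over $Y^\circ$, so it vanishes on $O_\Sigma$. Hence $\widetilde G$ is the pullback of $G$ over $O_\Sigma$.

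By Lemma \ref{l:hartogs}, the $q_*\cO_C$-module structure and the grading extend from $Y^\circ$ to $G|_O$. They are then defined on $\widetilde G$ over $O_\Sigma\cup\bP^1_{Y^\circ}$, and by the same lemma they extend everywhere. We obtain a graded family $\widetilde F$ of pure sheaves over $\Sigma$. The same two steps extend $s$, whose target is a line bundle.

The weights of $\bG_m$ at the generic points of $C$ are the same at all fixed points of $\Sigma_o$. So the only term of $\nu$ that varies is the weight of $\det R\Gamma(\widetilde F)$, which differs from $\det\Gamma(Z)^{-1}$ by a constant. The line bundle $\det\Gamma(Z(m'))$ is ample for $m'\gg0$. On $\Sigma_o$ it is isomorphic to $\det\Gamma(Z)$, because $Z$ is supported over the fixed finite set $\bP^1_o\smallsetminus O$. Therefore $\det R\Gamma(\widetilde F)$ is anti-ample on $\Sigma_o$.
\end{proof}

\subsection{Boundedness}
HN boundedness asks that, for points in a bounded family, every filtration with $\nu>0$ can be replaced, without decreasing $\nu$, by one whose associated graded lies in a bounded family.

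\begin{prop}\label{p:hn}
The invariant $\nu$ on $\Dec^{\gr}$ satisfies HN boundedness.
\end{prop}
\begin{proof}
In this proof constants may depend on the bounded family. Let $\phi$ have underlying flag $F=G_0\supset\dots\supset G_m\ne0$. The weights $u_0\le\dots\le u_m$ that make this flag a filtration of $(F,s)$ form a rational polyhedral cone, cut out by weights of $V$. This cone and the inner product on $\bR^{m+1}$ belong to a finite list. The numerator of $\nu$ is $\langle d,u\rangle$, for a vector $d$ in a fixed lattice.

Replace $u$ by the point of the cone nearest to $d$, which maximizes $\nu$. It is the projection of $d$ to the span of a face. So it lies in a fixed lattice and satisfies
\[
\|u\|^2=\langle d,u\rangle=\sum_{i\ge1}(u_i-u_{i-1})\,\chi(G_i)+O(\|u\|).
\]
The $\chi(G_i)$ are bounded above. Hence $\|u\|$ is bounded and $u$ takes finitely many values. The same equation now bounds $\chi(G_i)$ from below whenever $u_i>u_{i-1}$. By Grothendieck's lemma these saturated subsheaves form a bounded family.
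\end{proof}

Let $\bar F_\xi$ be the pullback of $F$, modulo torsion, to the normalization of the component $\xi$. The next estimate is uniform in the grading, which is what we will need in Section \ref{s:finite}.

\begin{lemma}\label{l:slopes}
Fix $b\ge0$. Suppose that $\nu\le b$ on all filtrations of a point $(F,s,\lambda)$ of $\Dec^{\gr}$. Then each graded piece $(\bar F_\xi)_w$ has a full flag whose quotients have degree $h_\xi w+O(1)$. The constant depends on $b$ but not on $\lambda$.
\end{lemma}
\begin{proof}
Semistable bundles of bounded rank and genus are bounded up to twist. So each $(\bar F_\xi)_w$ has a full flag, refining its Harder--Narasimhan filtration, whose quotients have degrees within $O(1)$ of the corresponding slopes. List these slopes as $\mu_{\xi,j}$ for $1\le j\le N$, and let $\lambda_{\xi,j}$ be the corresponding weights. Put $\delta_{\xi,j}=\mu_{\xi,j}/h_\xi-\lambda_{\xi,j}$. We must bound $\delta\in\bigoplus_\xi\bQ^N$.

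Consider the linear forms $\alpha$ given, on one summand $\bQ^N$, by a root or a weight of $V$. Fix a large integer $b_1$. Let $u$ be the point nearest to $\delta$ in the cone
\[
\{u:\ \alpha(u)\ge0\text{ for all }\alpha\text{ with }\alpha(\delta)\ge-b_1\}.
\]
The distance from a point to a polyhedral cone is at most a constant times the largest violation of its inequalities, and only finitely many cones occur. So $\|u-\delta\|=O(1)$.

Along each flag, $u$ satisfies the same monotonicity inequalities as $\delta$. It therefore defines a filtration $\phi$ of $F$ by graded saturated subsheaves. The section $s$ lies in the part of $\bar F_\xi(V)\otimes A$ of $\lambda$-weight zero, and has poles of bounded order. The quotient of that part by its subbundle of $\phi$-weight $\ge0$ is filtered by line bundles of degree $h_\xi\alpha(\delta)+O(1)$, where $\alpha(\lambda)=0$ and $\alpha(u)<0$. For these $\alpha(\delta)<-b_1$. If $b_1$ is large, the image of $s$ in the quotient vanishes, so $\phi$ is a filtration of $(F,s,\lambda)$.

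The Euler characteristic of a saturated subsheaf of $F$ differs by $O(1)$ from the total degree of the corresponding subbundles of the $\bar F_\xi$. Hence
\[
b\|u\|\ \ge\ \ell(\phi)-\langle\lambda,\phi\rangle=\langle\delta,u\rangle+O(\|u\|)=\|u\|^2+O(\|u\|).
\]
So $u$ is bounded, and so is $\delta$.
\end{proof}

\subsection{\texorpdfstring{$\Theta$}{Theta}-stratification and moduli spaces}

\begin{prop}\label{p:strat}
The invariant $\nu$ defines a $\Theta$-stratification of $\Dec$, and every $\Dec_{\le b}$ is quasi-compact. Up to rescaling the grading, the center of the stratum $\nu=b>0$ is the semistable locus of $\Dec^{\gr}$ with $\|\lambda\|=b$. The centers and the semistable locus of $\Dec$ have separated good moduli spaces.
\end{prop}
\begin{proof}
The stratification exists by (G1) and Propositions \ref{p:monotone} and \ref{p:hn}. Quasi-compactness is Lemma \ref{l:slopes} with $\lambda=0$.

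After rescaling, the HN filtration of a point is the unique maximizer of $m(\phi)=\ell(\phi)-\frac12\|\phi\|^2$, and then $\nu=\|\phi\|$. For a semistable point the maximizer is trivial. If the point has a grading $\lambda$, the maximizer is graded by uniqueness. Graded filtrations are stable under adding $\pm\lambda$, and
\[
m(\lambda+\phi)=m(\lambda)+\ell(\phi)-\langle\lambda,\phi\rangle-\tfrac12\|\phi\|^2 .
\]
So $\lambda$ is the maximizer exactly when $(F,s,\lambda)$ is semistable in $\Dec^{\gr}$. The last assertion follows from (G1), applied to each part of $\Dec^{\gr}$ with fixed weights and ranks. Its semistable locus is quasi-compact by Lemma \ref{l:slopes}.
\end{proof}

The next lemma is a relative Bia{\l}ynicki-Birula decomposition; compare \cite[\S5.5]{HL1}.

\begin{lemma}\label{l:lift}
Let $p:\cY'\to\cY$ be a projective morphism of stacks of finite type with affine diagonal. Let $\cS\subset\cY$ be a closed $\Theta$-stratum with center $\cZ$. Then $p^{-1}(\cS)$ is a finite union of $\Theta$-strata, each closed in the complement of the preceding ones. Their centers are projective over $\cZ$, compatibly with the gradings up to a positive multiple.
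\end{lemma}
\begin{proof}
Let $\phi\in\cS$, and take a point of $\cY'$ over $\phi(1)$. By properness, this lift of $\phi$ extends over a root stack of $\Theta$, of order bounded by the relative stabilizers. Rescale $\cS\subset\Filt(\cY)$ by a sufficiently divisible integer, and let $\cS'\subset\Filt(\cY')$ be its preimage. Then $\ev_1:\cS'\to\cY'$ has image $p^{-1}(\cS)$. It is a monomorphism because the diagonal of $p$ is finite and unramified. The center of $\cS'$ is the fixed locus of $\bG_m$ in $\cZ\times_\cY\cY'$, which is closed. In particular $\cS'$ has finite type.

Let $w$ be the locally constant function on $\cS'$ given by the weight of a relatively anti-ample line bundle. A point of $p^{-1}(\cS)$ over a complete discrete valuation ring $R$ gives $\Theta_R\to\cY$, with a lift over $\Theta_R\smallsetminus o$. Let $\Sigma\to\mathbb A^1_R$ be the normalized closure of the lift. If $\Sigma_o$ is finite, then $\Sigma=\mathbb A^1_R$ by purity, and the generic filtration extends over $R$. Otherwise $\Sigma_o$ is a chain of orbit closures from the limit of the generic filtration to that of the special one, so $w$ is strictly larger at the special point.

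It follows that $\ev_1$ is proper on the locus where $w$ is maximal. That locus is a closed $\Theta$-stratum. Remove it and repeat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}(2)]
The image $\cY$ of $\Phi$ is a closed substack of $\Dec$, so it inherits the stratification and the separated good moduli spaces. By part (1) it satisfies the existence part of the valuative criterion. By (G2) so does each $\cY_{\le b}$. Hence so does its closed stratum, and so does the center, which is a retract of that stratum. The good moduli spaces for $\cY$ are therefore proper. Now apply Theorem \ref{t:proj} and Lemma \ref{l:lift} over each $\cY_{\le b}$. The open stratum is $\Phi^{-1}(\cY^{ss})$.
\end{proof}

\begin{remark}
Relative GIT for $\Phi^{-1}(\cY^{ss})\to\cY^{ss}$ gives an open substack of semistable maps whose good moduli space is projective over that of $\cY^{ss}$, hence proper \cite{Alp}. We will not need it.
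\end{remark}

\section{Gromov--Witten classes}\label{s:finite}

In this section we prove Theorem \ref{t:A} by showing that only finitely many strata contribute.

\subsection{Weights on the centers}
Let $f$ be a point in the center of an unstable stratum of $\cM$. It lies over a semistable point $(F,s,\lambda)$ of $\Dec^{\gr}$. We normalize the weights of the canonical $\bG_m$ so that it induces the grading $\lambda$. It acts trivially on $C$, so $\rho_*f^*G$ is a graded sheaf for every bundle $G$ on $\cX$.

\begin{lemma}\label{l:weights}
Let $G$ be one of $\cR_\pm$, $T_U$, $\End(\cE)$, and write $\rho_*f^*G=\bigoplus_wG_w$. The number of nonzero summands is bounded, their weights are $O(\|\lambda\|)$, and
\[
\chi(G_w)=w\rk G_w+O(1).
\]
\end{lemma}
\begin{proof}
First let $G=\cE(V_1)\otimes A_1$, with $\cT$ adapted to $V_1$. The sheaf $\rho_*f^*G$ is pure, so its weights are its generic weights. This gives the first two claims. Away from the nodes and markings it agrees with the pushforward of $\bigoplus_\xi\bar F_\xi(V_1)\otimes A_1$. There are finitely many local types, so both sheaves have bounded colength in their sum.

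By Lemma \ref{l:slopes}, the weight $w$ part of $\bar F_\xi(V_1)$ is filtered by line bundles of degree $h_\xi w+O(1)$. This gives the formula for $\chi(G_w)$. It also gives $\chi(G')\le w\rk G'+O(1)$ for every subsheaf $G'\subset G_w$, and hence the reverse inequality for every quotient.

Each bundle in the statement is a subbundle of one bundle of this form and a quotient of another. Since $\rho_*$ is exact, both inequalities apply to it.
\end{proof}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem \ref{t:A}]
We work over an \'etale affine chart of $\Mbar_{g,n}$ and a smooth affine chart of $B$. Let $f$ be as above, and let $x_\xi\in\cX$ be the image of a general point of the component $\xi$. It is fixed by $\bG_m$. By Lemma \ref{l:weights}, the weight of $\cL$ at $f$ is
\[
-\sum_\xi h_\xi\sum_ww^2\dim(\cR_{x_\xi})_w+O(\|\lambda\|).
\]

The group $\bG_m$ maps into the automorphisms of the twisting that are trivial on $C$. Their identity component is a normal torus, so $\bG_m$ acts trivially on the Lie algebra of the automorphism group in $\fM^\tw$. Hence the negative part of $T_{\fM^\tw}$ lies in degree zero, and its determinant has weight $\le0$. By \eqref{e:tangent} and Lemma \ref{l:weights}, the weight of $\det T_\cM^{<0}$ is at most
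\[
\sum_\xi h_\xi\sum_{w<0}w^2\dim(T_{\cX,x_\xi})_w+O(\|\lambda\|).
\]

The weights of $f^*\cE$ at the markings are among its generic weights. So the weights of $\ev^*P$ are $O(\|\lambda\|)$, with a constant depending on $P$. The $\bL_j$ have weight zero. Adding up and using admissibility, all weights of $\cF(P)\otimes\det T_\cM^{<0}$ are at most
\[
-\epsilon\|\lambda\|^2+O(\|\lambda\|).
\]
This is negative once $\|\lambda\|$ exceeds some $b_0$.

Put $\cM_{\le b}=\Phi^{-1}(\Dec_{\le b})$, a finite union of strata. By Theorem \ref{t:C}(2), coherent sheaves on the open stratum and on the centers have finite cohomology over the chart. So (G3) shows that $R\Gamma(\cM_{\le b},\cF(P))$ is perfect, and that it is independent of $b\ge b_0$. It therefore equals the limit $R\Gamma(\cM,\cF(P))$.

For the second assertion, note that $\ev^{-1}(\cX^n)$ is the $\mu_r^n$-gerbe of the roots $\bL_j$ over $\cM^\flat$. The pushforward of $\cF(P)$ along it is $\cL\otimes\ev^*P$. Two choices $(\cE_1,\cT_1,r_1)$ and $(\cE_2,\cT_2,r_2)$ have a common refinement for the presentation $\cE_1\oplus\cE_2$. We conclude by Proposition \ref{p:refine} and the projection formula.
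\end{proof}

\begin{remark}\label{r:fubini}
The vanishing of local cohomology takes place on quasi-compact stacks, so it survives any base change. Thus $\Omega_{g,n,\beta}(P)$ commutes with derived base change on $\Mbar_{g,n}\times B$. In particular, a pushforward from a product of moduli stacks is perfect and can be computed one factor at a time. This is the meaning of $\boxtimes$ in Theorem \ref{t:B}.
\end{remark}

\section{The splitting axiom}

In this section we compactify the diagonal of $I$ and show that the boundary of $\cM$ is pulled back from this compactification.

\subsection{The compactified diagonal}
Let $\fL$ be the smooth stack of locally free log structures. Locally, an $S$-point is a set of divisors $t_1,\dots,t_m$.

\begin{defn}[Neck]
The \emph{neck} $\cN\to S$ classifies a $\mu_r$-torsor and factorizations $t_i\cong x_iy_i$ for $1\le i\le m$. Its \emph{ends} $\iota_\pm:B\mu_r\times S\to\cN$ are given by $x_i=1$ and by $y_i=1$ respectively, with the torsor inverted in the case of $\iota_-$.
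\end{defn}

Locally, $\cN$ is the locus $x_0=y_0=0$ in \eqref{e:chart}, for $J_e=\{0,\dots,m\}$ and $t_0=0$. Its good moduli space is $S$. So a bundle on $\cN$ has a type $(v_0,\dots,v_m)$, it is isomorphic to $E_v$ locally on $S$, and we may call it $\cT$-stable or moderate. For a bundle $G$, write $\Gamma_\cN(G)$ and $\Gamma_\pm(G)$ for its pushforwards to $S$ from the neck and from the ends.

\begin{lemma}\label{l:neck}
If $G$ is moderate, then $\Gamma_\cN(G)$ is a subbundle of $\Gamma_+(G)\oplus\Gamma_-(G)$.
\end{lemma}
\begin{proof}
Take $G=\cO(a)$. If $0<a_0<1$, all three sheaves vanish. If $a_0=0$, then $\Gamma_\cN$ is generated by $u_-$, which maps to $(\prod t_i^{ra_i},1)$. If $a_0=1$, it is generated by $u_+$, which maps to $(1,\prod t_i^{r(1-a_i)})$.
\end{proof}

\begin{defn}[Compactified diagonal]
Let $\Dbar\subset\Map_\fL(\cN,\cX)$ be the open substack of maps $f$ with $f^*\cE$ $\cT$-stable. Restriction to the ends gives $\iota:\Dbar\to I\times I$. We define the line bundle
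\[
\cL_\Delta:=\det\Gamma_+(f^*\cR)\otimes\det\Gamma_-(f^*\cR)\otimes\det\Gamma_\cN(f^*\cR)^{-1}.
\]
\end{defn}

\begin{proof}[Proof of Theorem \ref{t:C}(3)]
Since $\Gamma_\cN$ is exact, $\Dbar$ is smooth over $\fL$. The locus $m=0$ is $I$, and there $\iota=(\mathrm{id},\mathrm{inv})$. It remains to prove that $\iota$ is proper.

Suppose first that $\cX=B\GL_N$. Then $I=\bigsqcup_\zeta BG_\zeta$, where $\zeta$ runs over the $N$-dimensional representations of $\mu_r$ and $G_\zeta$ is the centralizer. The stack $\Dbar$ has finitely many points, so it has finite type. A nonempty fiber of $\iota$ classifies bundles on necks with trivializations at both ends. It is smooth and contains some $G_\zeta$ as a dense open substack. It suffices to check the valuative criteria for $g\in G_\zeta(\operatorname{Frac}R)$ \cite[Tags 0E95, 0CQM]{Sta}.

Fix a vertex $v_0$ representing $\zeta$. Its stabilizer in $W$ is the Weyl group of $G_\zeta$. There is an extension of $g$ with type $(v_0,\dots,v_m)$ and $t_i=\varpi^{l_i}$, $l_i>0$, exactly when
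\[
g\in G_\zeta(R)\,\varpi^{\,r\sum_il_i(v_i-v_0)}\,G_\zeta(R).
\]
The cones spanned by the $v_i-v_0$ form a complete simplicial fan. By the Cartan decomposition, an extension exists after a ramified base change, and its type and the $l_i$ are unique. By Lemma \ref{l:triang}(b), two extensions have canonically the same neck. Their generic isomorphism is a section of a moderate bundle, and it is integral at both ends. By Lemma \ref{l:neck} it extends uniquely, as does its inverse. So $\iota$ is proper.

For general $\cX$, let $\Dbar_0\to I_0\times I_0$ be the morphism just treated. A map $\cN\to\cX$ is a bundle $E$, a point of $X$, and an element of $\Gamma_\cN(E(V))\otimes A$ satisfying closed conditions. Points of $I$ have the same description with $\Gamma_\pm$. By Lemma \ref{l:neck} and the separatedness of $X$, the stack $\Dbar$ is closed in $\Dbar_0\times_{I_0\times I_0}(I\times I)$.
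\end{proof}

Choose one simplex $\sigma$ from each $W$-orbit in $\cT$, and a vertex $v_\sigma$ of it. Let $\Dbar_\sigma$ classify a point of $\Dbar$ and a subset $J'\subset\{1,\dots,m\}$ with two properties. The divisors $t_i$ vanish identically for $i\in J'$. The simplex spanned by $v_0$ and the $v_i$, $i\in J'$, pointed at $v_0$, is $W$-equivalent to $(\sigma,v_\sigma)$. This stack is smooth, and finite over $\Dbar$.

\begin{defn}[Gluing kernel]
We set
\[
\kappa:=\sum_{\sigma\in\cT/W}(-1)^{\dim\sigma}\bigl[R\iota_*(\cL_\Delta|_{\Dbar_\sigma})\bigr]\in K(I\times I).
\]
Let $\kappa_0=\kappa$ and $\kappa_{k+1}=\Omega_{0,2}(\kappa_k\boxtimes\kappa)$, where the two inner factors are inserted. Finally, put
\begin{equation}\label{e:eta}
\eta:=\sum_{k\ge0}(-1)^k\kappa_k\in K(I\times I)[[Q]].
\end{equation}
\end{defn}

The sum converges because $\Omega_{0,2}$ involves only $\beta\ne0$.

\subsection{Cutting a node}
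Let $\Gamma$ be a prestable graph with oriented edges. Write $\fM_\Gamma$ and $\Mbar_\Gamma$ for the products over its vertices. Write $\cM_\Gamma$ for the union of the products $\prod_v\cM_{g_v,n_v}(\cX,\beta_v)$ with $\sum\beta_v=\beta$.

\begin{prop}\label{p:cut}
The pushforward of $\cF(P)$ from $\cM\times_\fM\fM_\Gamma$ to $\Mbar_\Gamma\times B$ is perfect. Its class is that of the pushforward from $\cM_\Gamma$ with $P$ inserted at the legs and $\kappa$ at each edge.
\end{prop}
\begin{proof}
The constructions below take place independently at each edge, so we give them for a single edge $e$, with branches $p_\pm$.

\smallskip\noindent\textbf{Step 1: resolving the boundary.}
The stack $\cB\times_\fM\fM_\Gamma$ is \'etale locally the divisor $\tau^r=0$ in $\cB$, where $\tau=\prod_{i\in J_e}t_i$. Its structure sheaf has a filtration with quotients $\cO(-j\tau)|_{\tau=0}$, for $0\le j<r$. The normal crossings divisor $\tau=0$ has its \v Cech resolution by the loci $\{t_i=0,\ i\in J\}$, for nonempty $J\subset J_e$.

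The vertices $v_i$, $i\in J$, span a simplex in the orbit of one of our representatives $\sigma$. By Lemma \ref{l:triang}(b), this identifies $J$ canonically with the vertices of $\sigma$. So the signs in the resolution have no monodromy. Its terms are the structure sheaves of the stacks $\cB_\sigma$ of subsets $J$ of type $\sigma$, placed in degree $\dim\sigma$. Pull everything back to $\cM$, and put $\cM_\sigma=\cM\times_\cB\cB_\sigma$. It suffices to treat the pushforwards of
\begin{equation}\label{e:piece}
\cF(P)\otimes\bigoplus_{0\le j<r}\cO(-j\tau)\quad\text{from }\cM_\sigma,
\end{equation}
taken with the signs $(-1)^{\dim\sigma}$. We denote by $0\in J$ the index of $v_\sigma$.

\smallskip\noindent\textbf{Step 2: cutting the curve.}
Let $\fD$ classify a point of $\fM_\Gamma$, a twisting of the glued curve, and an index $0\in J_e$ with $t_0=0$. Let $\fM^\tw_\Gamma$ be the product of the stacks $\fM^\tw_{g_v,n_v}$. Define $\fM_\Gamma^\tw\times\fL\to\fD$ by taking $t_1,\dots,t_m$ from $\fL$, and taking $t_0$ to be the zero section of the line bundle for which
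\[
\cO(-\tau)=\bL_+\otimes\bL_- .
\]
This makes sense because $t_e$ is the zero section of $(\bL_+\otimes\bL_-)^{-r}$. The morphism forgets only the choice of the root $\bL_+$. So it is a $\mu_r$-gerbe, and $\mu_r$ acts on $\bL_+$ and $\bL_-$ by inverse characters. Consequently
\begin{equation}\label{e:gerbe}
\bigoplus_{0\le j,j'<r}\bL_+^j\otimes\bL_-^{j'}\quad\text{pushes forward to}\quad\bigoplus_{0\le j<r}\cO(-j\tau).
\end{equation}

Over $\fM_\Gamma^\tw\times\fL$, let $\cC$ be the glued twisted curve and $\widetilde\cC$ the cut one. There are maps $\widetilde\cC\to\cC\leftarrow\cN$. Near $p_+$, the first takes $x_0$ to be the tautological root of $p_+$, with $y_0=0$ and $(x_i,y_i)=(1,t_i)$ for $i\ge1$. It is defined symmetrically near $p_-$. The second identifies $\cN$ with the locus $x_0=y_0=0$, whose gerbe is trivialized by $\bL_+$. The two maps agree on $B\mu_r\sqcup B\mu_r$, which is included in $\widetilde\cC$ as the gerbes at $p_\pm$ and in $\cN$ as the ends.

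For a moderate bundle $G$ on $\cC$, we claim that the sequence of sheaves on $C$
\begin{equation}\label{e:MV}
0\to\rho_*G\to\tilde\rho_*(G|_{\widetilde\cC})\oplus\Gamma_\cN(G)\to\Gamma_+(G)\oplus\Gamma_-(G)\to0
\end{equation}
is exact, where $\tilde\rho:\widetilde\cC\to C$. Take $G=\cO(a)$ and use \eqref{e:sections}. If $0<a_0<1$, then $u_+$ and $u_-$ each generate the sections on one branch and vanish on the other, and all the terms $\Gamma$ are zero. If $a_0=0$, put $t^a=\prod t_i^{ra_i}$. The section $\varphi(x)u_++\psi(y)u_-$ restricts to
\[
\bigl(x\varphi(x)+t^a\psi(0),\ \psi(y),\ \psi(0)\bigr)
\]
on the two branches and the neck. These are exactly the triples that match at both ends. The case $a_0=1$ is symmetric, and the last arrow is clearly surjective.

\smallskip\noindent\textbf{Step 3: cutting the map.}
We claim that restriction is an equivalence
\begin{equation}\label{e:cutiso}
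\cM\times_{\fM^\tw}(\fM^\tw_\Gamma\times\fL)\ \xrightarrow{\ \sim\ }\ \cM_\Gamma\times_{I\times I}\Dbar .
\end{equation}
Over a strictly henselian base, take $\cT$-stable bundles on $\widetilde\cC$ and on $\cN$, identified at the ends. The bundle on $\cN$ is isomorphic to some $E_v$. The induced isomorphisms at the ends extend to neighborhoods of $p_\pm$ in $\widetilde\cC$. So near the node the pair is the restriction of $E_v$. By \eqref{e:MV} for $\End(E_v)$ and the proof of Lemma \ref{l:descent}, it comes from a unique bundle $E$ on $\cC$.

The map $\cN\to X$ factors through the base. So the maps to $X$ glue, and Kontsevich stability is the same on both sides. By \eqref{e:MV} for $E(V)$ and $E(V')$, the sections $s$ glue uniquely and satisfy the equations of $U$. Thus \eqref{e:cutiso} is an equivalence of classical truncations. By \eqref{e:MV} for $f^*T_U$ and $\End(E)$, it is an isomorphism on tangent complexes over $\fM_\Gamma^\tw\times\fL$. The claim follows.

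\smallskip\noindent\textbf{Step 4: conclusion.}
By \eqref{e:MV} for $f^*\cR_\pm$, the equivalence identifies $\cL$ with $\cL\boxtimes\cL_\Delta$. It exhibits $\cM_\Gamma\times_{I\times I}\Dbar_\sigma$ as the pullback to $\cM_\sigma$ of the gerbe in Step 2. By \eqref{e:gerbe}, the complex \eqref{e:piece} is the pushforward of $\cF(P\boxtimes\cO)\boxtimes\cL_\Delta$ along this gerbe.

Push this complex forward to $\cM_\Gamma$ instead. Since $\iota$ is proper, base change and the projection formula give $\cF\bigl(P\boxtimes R\iota_*(\cL_\Delta|_{\Dbar_\sigma})\bigr)$. Its pushforward to $\Mbar_\Gamma\times B$ is perfect by Remark \ref{r:fubini}. Summing over $\sigma$ completes the proof.
\end{proof}

\subsection{Gluing stable curves}

\begin{proof}[Proof of Theorem \ref{t:B}]
Let $\Gamma_0$ be the stable graph of the gluing morphism, with either orientation of its edge. Let $\Gamma_k$ be obtained by inserting $k$ vertices of genus zero on that edge. By Remark \ref{r:fubini}, $\gl^*\Omega_{g,n,\beta}(P)$ is the pushforward of $\cF(P)$ from $\cM\times_{\Mbar_{g,n}}\Mbar_{\Gamma_0}$.

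We argue as in \cite{Giv,Lee}. Stabilization $\fM\to\Mbar_{g,n}$ is flat. The smoothing parameter of a node pulls back to the product of the smoothing parameters along the chain contracted to it. So $\fM\times_{\Mbar_{g,n}}\Mbar_{\Gamma_0}$ is locally a normal crossings divisor, whose branches are ordered along the chain. The stack of its $(k+1)$-fold intersections is $\fM_{\Gamma_k}$. Its structure sheaf is therefore resolved by those of the $\fM_{\Gamma_k}$.

Pull this resolution back to $\cM$. Finitely many terms survive, since every inserted vertex must have positive degree in $X$. By Proposition \ref{p:cut} and Remark \ref{r:fubini}, the $k$th term contributes the insertion of $(-1)^k\kappa_k$ at the edge of $\Gamma_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:wdvv}]
Commutativity holds because $\Omega_{0,3}$ is symmetric. By Theorem \ref{t:B}, the two triple products are the restrictions of
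\[
\Omega_{0,4}(P_1\boxtimes P_2\boxtimes P_3\boxtimes\eta)\in K(\Mbar_{0,4}\times I)[[Q]]
\]
to two boundary points of $\Mbar_{0,4}\cong\bP^1$. These points have the same class in $K(\bP^1)$.
\end{proof}

\section{Quantum operations on \texorpdfstring{$\Rep(\GL_N)$}{Rep(GL(N))}}

In this section we compute the gluing kernel for
\[
\cX=(\bC^N)^{\oplus q}/\GL_N,\qquad\cR=k(\cE\oplus\cE^\vee),\qquad 2k>q\ge0 .
\]
This level is admissible, and $(\cT_0,1)$ is fine. So $I=\cX$ and $K(I)=\Rep(\GL_N)$. The good moduli space is a point, so $\eta=\kappa$.

For $q=0$, Lemma \ref{l:gieseker} identifies $\cM$ with the union over $d$ of the stacks $\Mbar_{g,n,0}(B\GL_N,d)$ of \cite{HF}. Serre duality identifies $\cL$ with their $\cL_{\mathrm{lev}}^k$.

Let $E_\pm$ be the standard representations of the two factors of $\GL_N\times\GL_N$. Let $\Gr$ be the Grassmannian of $N$-planes $\mathsf S\subset E_+\oplus E_-$, with quotient bundle $\mathsf Q$.

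\begin{thm}\label{t:example}
Take $v_\sigma$ to be the smallest vertex of $\sigma$. Then
\[
\eta=\chi\bigl(\Gr,\ (\det\mathsf Q)^{2k-1}\otimes\textstyle\bigwedge_{-1}(\mathsf Q^\vee)^{\otimes q}\bigr)\otimes(\det E_+)^{-k}\otimes(\det E_-)^{1-k},
\]
where $\bigwedge_{-1}$ is the alternating sum of the exterior powers. For $q=0$ this is the sum of $V_\lambda\boxtimes V_\lambda^\vee$ over the highest weights with $k>\lambda_1\ge\dots\ge\lambda_N\ge-k$.
\end{thm}
\begin{proof}
Let $Z$ be the fiber of $\Dbar_0\to B\GL_N\times B\GL_N$. It is smooth and proper. It has trivial stabilizers, because the $v_i-v_0$ extend to a basis of $\bZ^N$. By Lemma \ref{l:neck}, $\mathsf S=\Gamma_\cN(E)$ defines an equivariant birational morphism $\varphi:Z\to\Gr$.

Let $D\subset Z$ be the union of the boundary divisors $t_i=0$ with $v_i>v_0$. With our choice of $v_\sigma$, the alternating sum of the structure sheaves of the strata indexed by $\sigma$ is $[\cO(-D)]$. The proof of Lemma \ref{l:neck} shows that $D$ is the reduced preimage of the divisor $Y\subset\Gr$ where $\mathsf S\to E_+$ is not invertible.

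Since $D=\lceil\varepsilon\varphi^*Y\rceil$ for small $\varepsilon>0$, relative Kawamata--Viehweg vanishing gives $R^i\varphi_*\omega_Z(D)=0$ for $i>0$. The divisor $Y$ is locally defined by a generic determinant, so $(\Gr,Y)$ is log canonical. Hence $\varphi_*\omega_Z(D)=\omega_{\Gr}(Y)$. By duality,
\[
R\varphi_*\cO(-D)=\cO(-Y)=(\det\mathsf Q)^{-1}\otimes\det E_- .
\]

The cokernels in Lemma \ref{l:neck} for $E$ and $E^\vee$ are $\mathsf Q$ and $\mathsf S^\vee$. So $\cL_\Delta=(\det\mathsf Q)^{2k}\otimes(\det E_+\otimes\det E_-)^{-k}$. Finally, $\Dbar$ is the total space of $\mathsf S^{\oplus q}$ inside $(E_+\oplus E_-)^{\oplus q}$, and its Koszul class is $\bigwedge_{-1}(\mathsf Q^\vee)^{\otimes q}$. This proves the first formula.

For $q=0$, Borel--Weil identifies the Euler characteristic with the Schur functor of $E_+\oplus E_-$ for the $N\times(2k-1)$ rectangle. This is the sum, over the partitions $\mu$ in the rectangle, of $V_\mu\boxtimes(V_\mu^\vee\otimes\det^{2k-1})$. Put $\lambda=\mu-(k,\dots,k)$.
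\end{proof}

\subsection*{The case $N=1$}
Write $x$ and $y$ for the classes of $E_+$ and $E_-$. The kernel is a Bezoutian:
\[
\eta=x^{-k}y^{1-k}\,\frac{b(x)-b(y)}{x-y},\qquad b(x)=x^{2k}(1-x^{-1})^q .
\]
For $q=0$, the line bundle $\cL$ has weight $-2kd$ at $\cO_{\bP^1}(d)$. So $\Omega_{0,3}(x^i\boxtimes x^j\boxtimes x^l)$ is $1$ if $2k$ divides $i+j+l$, and $0$ otherwise. Hence $x^i*x^j=x^l$, where $l\equiv i+j$ modulo $2k$ and $-k<l\le k$. The products span the group ring of $\bZ/2k$, which is the abelian Verlinde algebra.

\end{document}
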